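# Stochastic complex Ginzburg-Landau equation as the scaling limit of a driven-dissipative Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Bose-Hubbard model with pumping and losses on a three-dimensional discrete torus. Its state obeys a Lindblad equation, and the number of particles per site stays of order one. We prove that, near the condensation threshold, its large-scale correlation functions converge to those of the renormalized complex Ginzburg-Landau equation with space-time white noise. The quantum steady states converge to the invariant measure of that equation, which in the equilibrium case is the complex $\Phi^4_3$ measure. The first half of the paper reduces the quantum evolution of an arbitrary state to a lattice diffusion. The second half finds the limit of this diffusion by paracontrolled calculus.

**Contents**

1. Introduction
2. CGL from the Lindblad equation
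3. Proof of relaxation to coherent states
4. The lattice equation by paracontrolled calculus
5. Proof of the stochastic estimates

A. The Lindblad semigroup

## 1. Introduction

The stochastic complex Ginzburg-Landau (CGL) equation

$$\partial_tu=(\mathsf i+\mu)\Delta u+\lambda u-\nu|u|^2u+\xi,\qquad t>0,\quad x\in\mathbf T^3,\tag{1.1}$$

is the standard model for the condensation of bosons that are continually pumped and lost, such as photons and exciton-polaritons [SHAD13, SBD16]. Here $\mu>0$, $\lambda,\nu\in\mathbf C$, and $\xi$ is complex space-time white noise. In three dimensions the equation needs two divergent counterterms. Hoshino, Inahama and Naganuma [HIN17] solved it locally in time. Hoshino [Hos18] solved it globally under the condition

$$\mu>1/\sqrt8,\qquad \operatorname{Re}\nu>0.\tag{1.2}$$

The underlying physical system is a quantum many-body system, described by a Lindblad equation. Physicists pass from it to (1.1) by discarding terms of a functional integral; see [SBD16], and [ZHCM26] for a lattice model of the type studied here.

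There are many rigorous derivations of singular classical fields from quantum systems in thermal equilibrium. Hartree measures were obtained in [LNR21, FKSS22], the $\Phi^4_2$ measure in [FKSS25], and the $\Phi^4_3$ measure in [NZZ25]; see also [Lia26]. Time-dependent correlations were treated in [FKSS19] for the one-dimensional cubic Schrödinger equation, and in [NZZ26] for Hartree equations in dimensions two and three. These works start from an explicit Gibbs state, and the limiting evolutions are Hamiltonian. The dynamic $\Phi^4_3$ model has been derived from classical microscopic models [HM18a, ZZ18, HX18, GMW23]. As far as we know, no singular stochastic PDE has been derived from a quantum many-body evolution.

Three obstacles arise. First, the model below has a bounded mean number of particles per site, so it is not semiclassical at the lattice scale. Second, there is no formula for its steady state, and no a priori reason for that state to have a classical description. Third, the quantum corrections to the noise are small, but they meet divergent products and leave a finite contribution.

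The purpose of this paper is to derive (1.1) from the driven-dissipative Bose-Hubbard model on $L^3$ sites, with on-site interaction and two-body loss of strength $1/L$. This is the scaling in which the nonlinearity acts exactly at the size of the system. Theorem 2.1 gives the convergence of the dynamics and of the steady states, including time-dependent correlation functions. Detailed balance is not assumed.

The main new step is Proposition 2.4: every initial state becomes a mixture of coherent states, up to an error in trace norm smaller than any power of $1/L$. We prove it by designing a continuous measurement, with feedback, under which the quantum variance decays exponentially. The family of measurements comes from [WD01], and the idea that such measurements localize states from [GP93]. Related results for mixtures of Gaussian states are in [HRR25, GGCT25]. A mixture of coherent states then evolves by a lattice equation with multiplicative noise, as is well known in quantum optics [DG80]. We show that this equation comes down from infinity uniformly in $L$, and that it converges to (1.1) after a third, finite, renormalization.

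We comment on the range of parameters. Condition (1.2) is assumed throughout. Its first half is used only in Lemma 3.1. We do not treat smaller $\mu$, and our method does not reach the Hamiltonian case $\mu=\operatorname{Re}\nu=0$.

The rest of the paper is arranged as follows. Section 2 opens with the main result, and deduces it from Proposition 2.4 and Theorem 4.1. Section 3 proves Proposition 2.4. Section 4 states Theorem 4.1, on the lattice equation, and proves it from two stochastic estimates. These are established in Section 5. Appendix A constructs the quantum evolution.

**Notations.** We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of $\epsilon=1/L$ and of the initial data. The parameter $\epsilon$ is always small. A quantity is $O(\epsilon^\infty)$ if it is $O(\epsilon^k)$ for every $k$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\epsilon^\infty)$. We fix

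$$\kappa=10^{-2},\qquad\sigma=\tfrac12+2\kappa,\qquad\delta=10^{-4}.$$

By (1.2) we can also fix $p\in(3,4)$ with $p-2<2\mu\sqrt{p-1}$. We set $\vartheta=(p-3)/(2p)$.

## 2. CGL from the Lindblad equation

We first define the model and state the main result.

Let $\mathbf T_\epsilon=(\epsilon\mathbf Z/\mathbf Z)^3$. Integration over $\mathbf T_\epsilon$ means $\epsilon^3\sum_x$, and $\Delta_\epsilon f(x)=\epsilon^{-2}\sum_{y\sim x}(f(y)-f(x))$. On $\bigotimes_{x\in\mathbf T_\epsilon}\ell^2(\mathbf N)$ let $a_x,a_x^*$ be the annihilation and creation operators, with $[a_x,a_y^*]=\delta_{xy}$. Put $n_x=a_x^*a_x$. The Lindblad generator is

$$\mathcal L\rho=-\mathsf i[H,\rho]+\sum_J\Big(J\rho J^*-\tfrac12J^*J\rho-\tfrac12\rho J^*J\Big),$$

$$H=\sum_{\{x\sim y\}}(a_x-a_y)^*(a_x-a_y)-\epsilon^2\operatorname{Im}m_\epsilon\sum_xn_x+\frac{\epsilon\operatorname{Im}\nu}2\sum_xa_x^{*2}a_x^2 .$$

Here $J$ runs over the following operators, indexed by sites or by unoriented edges:

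$$a_x^*,\qquad(1-2\epsilon^2\operatorname{Re}m_\epsilon)^{1/2}a_x,\qquad(2\mu)^{1/2}(a_x-a_y),\qquad(\epsilon\operatorname{Re}\nu)^{1/2}a_x^2 .$$

They describe pumping, one-body loss, momentum-dependent loss and two-body loss. The commutation relations give

$$\mathcal L^*a_x=\epsilon^2(\mathsf i+\mu)\Delta_\epsilon a_x+\epsilon^2m_\epsilon a_x-\epsilon\nu a_x^*a_x^2.\tag{2.1}$$

We use diffusive time, and write $S_t=e^{t\epsilon^{-2}\mathcal L}$ and $\rho_t=S_t\rho_0$.

Let $G(t,x)$ be the kernel of $P_t=e^{t((\mathsf i+\mu)\Delta_\epsilon-1)}$, extended by zero to $t<0$. For $z=(t,x)$ let $\mathsf C(z)=\int G(z+z')\overline{G(z')}\,dz'$. We choose

$$m_\epsilon=\lambda+2\nu c_1-c_2-c_3,$$

$$c_1=\mathsf C(0),\qquad c_2=4\nu^2\!\int G|\mathsf C|^2+2|\nu|^2\!\int\overline G\,\mathsf C^2,\qquad c_3=2\nu^2\epsilon^2\!\int G^2\,\overline{\mathsf C}.\tag{2.2}$$

Then $c_1\asymp\epsilon^{-1}$, $c_2=O(|\log\epsilon|)$ and $c_3=O(1)$.

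By the solution of (1.1) we mean the limit of the solutions with spatially smeared noise and with $\lambda$ replaced by $\lambda+2\nu c_1-c_2$, the constants being computed on $\mathbf T^3$ for the smeared noise. For $\lambda=\nu$ this is the solution in [HIN17, Theorem 4.1].

Let $D_j$, $j\ge-1$, be the Littlewood-Paley blocks on $\mathbf T^3$, and let $\mathcal C^\alpha$ be the completion of smooth functions under $\|f\|_\alpha=\sup_j2^{\alpha j}\|D_jf\|_\infty$. On $\mathbf T_\epsilon$, let $j_*$ be the largest integer with $2^{j_*}\le L/100$. We keep $D_j$ for $j<j_*$, set $D_{j_*}=1-\sum_{j<j_*}D_j$, and define $\|\cdot\|_\alpha$ by the same formula. We regard $\iota f=\sum_{j<j_*}D_jf$ as a trigonometric polynomial on $\mathbf T^3$.

For $\alpha\in\mathbf C^{\mathbf T_\epsilon}$, let $\Lambda_\alpha$ be the projection onto the coherent state, the joint eigenvector of the $a_x$ with eigenvalues $\alpha_x$. A simultaneous measurement of all the amplitudes in a state $\rho$ has the Husimi law

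$$Q_\rho(d\alpha)=\pi^{-L^3}\operatorname{Tr}(\rho\Lambda_\alpha)\,d\alpha .$$

The *field law* of $\rho$ is the law of $\iota(\epsilon^{-1/2}\alpha)$ under $Q_\rho$. The corresponding Fourier modes are $\hat a_k=\epsilon^{5/2}\sum_xe^{-2\pi\mathsf ik\cdot x}a_x$.

**Theorem 2.1.** *Assume (1.2) and let $\lambda\in\mathbf C$. Then (1.1) has a unique invariant probability measure $\Pi$ on $\mathcal C^{-3/5}$. Consider either of the following situations.*

- *(a) $\rho_0^\epsilon=\Lambda_{\epsilon^{1/2}u_0}$ for some $u_0\in C(\mathbf T^3)$, $s_\epsilon=0$, and $u$ solves (1.1) with initial value $u_0$.*
- *(b) The states $\rho^\epsilon_0$ are arbitrary, $s_\epsilon\to\infty$, and $u$ is the stationary solution of (1.1).*

*Then the following hold as $\epsilon\to0$.*

1. *For every $t>0$, the field law of $\rho^\epsilon_{s_\epsilon+t}$ converges weakly on $\mathcal C^{-3/5}$ to the law of $u(t)$.*
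2. *Let $0<t_1\le\dots\le t_n$, and let $f_j,h_j$ be holomorphic polynomials in finitely many Fourier coefficients. Set $\mathcal M_jA=f_j(\hat a)A\,h_j(\hat a)^*$. Then*
$$\operatorname{Tr}\big[\mathcal M_nS_{t_n-t_{n-1}}\cdots\mathcal M_2S_{t_2-t_1}\mathcal M_1\rho^\epsilon_{s_\epsilon+t_1}\big]\longrightarrow\mathbf E\prod_{j=1}^nf_j(u(t_j))\overline{h_j(u(t_j))}.$$

*In particular, the field laws of any steady states converge to $\Pi$. If $\nu=\nu_0(\mathsf i+\mu)$ with $\nu_0>0$, then $\Pi$ is the complex $\Phi^4_3$ measure, namely the limit under $\iota$ of the probability measures proportional to*

$$\exp\Big(-\int_{\mathbf T_\epsilon}\big(2\mu|\nabla_\epsilon u|^2+\mu\nu_0|u|^4-2\operatorname{Re}(m_\epsilon+c_3)|u|^2\big)\Big)\,du.\tag{2.3}$$

**Remark 2.2.** Steady states exist, because time averages of $\rho_t$ are precompact in trace norm by Lemma 3.2. The case $n=1$ of assertion 2 gives the limits of the Fourier matrix elements of all rescaled reduced density matrices. The proof also shows that the mean of $n_x$ is $\epsilon c_1+o(1)$, which is of order one.

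### 2.1 Evolution of coherent states

Write $\partial_x=\partial/\partial\alpha_x$. We use the standard identities

$$a_x\Lambda_\alpha=\alpha_x\Lambda_\alpha,\qquad a_x^*\Lambda_\alpha=(\bar\alpha_x+\partial_x)\Lambda_\alpha\tag{2.4}$$

and their adjoints. Put $\beta_x=\epsilon^2(\mathsf i+\mu)\Delta_\epsilon\alpha_x+\epsilon^2m_\epsilon\alpha_x-\epsilon\nu|\alpha_x|^2\alpha_x$. Substituting (2.4) into $\mathcal L$, we find

$$\mathcal L\Lambda_\alpha=\sum_x\Big(\beta_x\partial_x+\bar\beta_x\bar\partial_x+\partial_x\bar\partial_x-\frac{\epsilon\nu}2\alpha_x^2\partial_x^2-\frac{\epsilon\bar\nu}2\bar\alpha_x^2\bar\partial_x^2\Big)\Lambda_\alpha.\tag{2.5}$$

This operator generates a diffusion only where $\epsilon|\nu||\alpha_x|^2\le1$, so we introduce a cutoff. Fix a smooth compactly supported $\theta:\mathbf C\to\mathbf C$ with $|\theta|\le\frac12$ and $\theta(z)=z$ for $|z|\le\frac14$. Put

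$$g_1=\Big(\tfrac12+\tfrac12\sqrt{1-|\theta|^2}\Big)^{1/2},\qquad g_2=-\frac\theta{2g_1}.$$

Then $g_1^2+|g_2|^2=1$ and $2g_1g_2=-\theta$. Let $B_x$ be independent two-sided complex Brownian motions with $\mathbf E|B_x(t)|^2=\epsilon^{-3}|t|$. The *lattice equation* is

$$du=\big((\mathsf i+\mu)\Delta_\epsilon u+m_\epsilon u-\nu|u|^2u\big)dt+g_1(\epsilon^2\nu u^2)\,dB+g_2(\epsilon^2\nu u^2)\,d\bar B.\tag{2.6}$$

Itô's formula for $\sum_x|u_x|^2$ shows that it is globally solvable. It also gives $\mathbf E\|u(t)\|_\infty^k\le\epsilon^{-C_k}$ on bounded time intervals if $\|u(0)\|_\infty\le\epsilon^{-1}$. Write $\Lambda(t)=\Lambda_{\epsilon^{1/2}u(t)}$, and let $\tau$ be the first time that $\epsilon^2|\nu|\|u\|_\infty^2\ge\frac14$.

**Lemma 2.3.** *Let $0\le s\le t$, and let $\Phi$ be an integrable random variable measurable at time $s$. Then, in trace norm,*

$$\big\|S_{t-s}\mathbf E[\Phi\Lambda(s)]-\mathbf E[\Phi\Lambda(t)]\big\|_{\rm tr}\le2\,\mathbf E[|\Phi|;\tau\le t].$$

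*Proof.* Before $\tau$, the generator of $\epsilon^{1/2}u$ is $\epsilon^{-2}$ times the operator in (2.5). Hence $r\mapsto S_{t-r}\Lambda(r)$ is a martingale between $s$ and $\tau'=(\tau\vee s)\wedge t$. The difference in the statement therefore equals $\mathbf E[\Phi(S_{t-\tau'}\Lambda(\tau')-\Lambda(t))]$. The integrand vanishes if $\tau>t$. ∎

### 2.2 Reduction to the lattice equation

The following result is proved in Section 3.

**Proposition 2.4.** *For every state $\rho$ there is a probability measure $\mathsf P$ on $\{\alpha:\epsilon|\alpha_x|^2\le\epsilon^{\vartheta/2}\text{ for all }x\}$ such that*

$$\Big\|S_\epsilon\rho-\int\Lambda_\alpha\,\mathsf P(d\alpha)\Big\|_{\rm tr}=O(\epsilon^\infty),$$

*uniformly in $\rho$.*

*Proof of Theorem 2.1, assuming Proposition 2.4 and Theorem 4.1.* The existence and uniqueness of $\Pi$ is Theorem 4.1(3).

In case (a), set $T=0$ and let $u^\epsilon$ solve (2.6) from $u_0$. In case (b), fix $T\ge2$. Apply Proposition 2.4 to $\rho^\epsilon_{s_\epsilon-T-\epsilon}$, and let $\epsilon^{1/2}u^\epsilon(0)$ have law $\mathsf P$. In both cases $\|u^\epsilon(0)\|_\infty\le\epsilon^{-1+\vartheta/4}$. Lemma 2.3 and Theorem 4.1(1) give

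$$\|\rho^\epsilon_{s_\epsilon+t}-\mathbf E\Lambda(T+t)\|_{\rm tr}=O(\epsilon^\infty).\tag{2.7}$$

The Husimi law of $\Lambda_\alpha$ is that of $\alpha+\zeta$, where the $\zeta_x$ are independent standard complex Gaussians. The block $D_j(\epsilon^{-1/2}\zeta)$ has standard deviation $O(\epsilon2^{3j/2})$, so $\|\epsilon^{-1/2}\zeta\|_{-3/5}\to0$ in probability. Thus the field law has the same limit points as the law of $\iota u^\epsilon(T+t)$.

Next let $\Phi_j$ be the value of $f_j\overline{h_j}$ at $u^\epsilon(T+t_j)$. By (2.4), $\mathcal M_j\Lambda(T+t_j)=\Phi_j\Lambda(T+t_j)$. Start from (2.7), and apply this identity and Lemma 2.3 alternately. All the operators that occur have weighted norms $\|\cdot\|_{(k)}$, defined in Appendix A, bounded by powers of $\epsilon^{-1}$; in case (b) this uses Lemma 3.2. By (A.2), errors that are $O(\epsilon^\infty)$ in trace norm remain so after applying $\mathcal M_j$. Hence the trace in assertion 2 equals

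$$\mathbf E[\Phi_1\cdots\Phi_n]+O(\epsilon^\infty).$$

The products $\Phi_1\cdots\Phi_n$ are uniformly integrable by Theorem 4.1(1).

Case (a) now follows from Theorem 4.1(2).

In case (b), Theorem 4.1(1) shows that $\|u^\epsilon(1)\|_{-\sigma}$ is tight, and that $\|u^\epsilon(1)\|_\infty\lesssim\epsilon^{-1/2-\delta}$ w.o.p. Apply the Markov property and Theorem 4.1(2). Every subsequence has a further one along which the finite-dimensional distributions of $\iota u^\epsilon(1+\cdot)$ converge to those of a solution of (1.1). By Theorem 4.1(3), its law after time $T-1$ is within $Ce^{-cT}$ of the stationary law in total variation, and its moments are bounded uniformly in $T$. The quantum quantities do not depend on $T$, so we may let $T\to\infty$.

Finally let $\nu=\nu_0(\mathsf i+\mu)$. The additive lattice equation of Section 4 preserves (2.3). Indeed, it is the Langevin equation of (2.3), plus a Hamiltonian drift that conserves both $\int|u|^2$ and $\int(2|\nabla_\epsilon u|^2+\nu_0|u|^4)$. Under (2.3) we have $\|u\|_\infty\le\epsilon^{-1+\vartheta/4}$ w.o.p., by the last assertion of Lemma 3.2. The argument for case (b) then shows that (2.3) converges to $\Pi$. ∎

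## 3. Proof of relaxation to coherent states

We first show that the occupation numbers quickly become much smaller than $\epsilon^{-1}$. We then show that, in this range, the quantum variance decays.

### 3.1 Estimates of occupation numbers

For $x_0\in\mathbf T_\epsilon$ and $r\in[\epsilon,1]$, let $\varpi_x$ be the probability vector proportional to $(1+|x-x_0|/r)^{-4}$. For $e\in\{0,1\}$ set

$$f(z)=(e+|z|^2)^{p/2},\qquad U(\alpha)=\sum_x\varpi_xf(\alpha_x).$$

The next lemma is a lattice form of the local $L^p$ estimate for the deterministic CGL equation [DGL94, GV96].

**Lemma 3.1.** *The derivative of $U$ at $\alpha$ in the direction $(\mathsf i+\mu)\Delta_\epsilon\alpha$ is at most $Cr^{-2}U(\alpha)$.*

*Proof.* The Hessian of $f$ on $\mathbf C=\mathbf R^2$ has eigenvalues $l_1=p(e+|z|^2)^{p/2-1}$ and $l_2\in[l_1,(p-1)l_1]$. In its eigenbasis,

$$(\mathsf i+\mu)h\cdot\nabla^2f\,h=\mu(l_1h_1^2+l_2h_2^2)\pm(l_2-l_1)h_1h_2 .$$

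This is at least $c\,l_1|h|^2$ by the choice of $p$. Sum by parts, and integrate the Hessian along the segment from $\alpha_y$ to $\alpha_x$. With $h=\alpha_x-\alpha_y$ and $M^2=e+|\alpha_x|^2+|\alpha_y|^2$, the edge $\{x,y\}$ contributes at most

$$\epsilon^{-2}\varpi_x\big(-cM^{p-2}|h|^2+C(\epsilon/r)M^{p-1}|h|\big)\le Cr^{-2}\varpi_xM^p.$$

Summing over the edges proves the lemma. ∎

**Lemma 3.2.** *For every initial state, every $t\ge\epsilon^{3/2}$, and all $x$ and $k\in\mathbf N$,*

$$\operatorname{Tr}[(\epsilon n_x)^k\rho_t]\le\int(\epsilon|\alpha_x|^2)^k\,dQ_{\rho_t}\le C_k\epsilon^{\vartheta k}.$$

*The second bound also holds for $\alpha=\epsilon^{1/2}u$ under (2.3).*

*Proof.* The first inequality is $n_x^k\le a_x^ka_x^{*k}$. For the second, Fatou's lemma allows us to assume that $\rho_0$ is regular in the sense of Appendix A.

By (2.4) and integration by parts, $\frac d{dt}\int\varphi\,dQ_{\rho_t}=\epsilon^{-2}\int\mathcal G\varphi\,dQ_{\rho_t}$ for a differential operator $\mathcal G$ with $\mathcal G1=0$. The two-body terms contribute, at each site,

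$$\epsilon\operatorname{Re}\nu\,(\bar\alpha-\partial)^2(\alpha-\bar\partial)^2-\frac{\epsilon\bar\nu}2(\bar\alpha-\partial)^2\alpha^2-\frac{\epsilon\nu}2(\alpha-\bar\partial)^2\bar\alpha^2 .$$

Hence $\mathcal G$ is the sum of three parts:

- the drift $\sum_x(\beta_x\partial_x+\bar\beta_x\bar\partial_x)$;
- second derivatives at equal or adjacent sites, with bounded constant coefficients;
- single-site derivatives of order $1\le j\le4$, with coefficients $O(\epsilon\langle\alpha_x\rangle^j)$, where $\langle z\rangle^2=1+|z|^2$.

Take $e=1$ and $r=\epsilon^{3/4}$. Since $\varpi_x\langle\alpha_x\rangle^p\le U$, a derivative of $U^k$ of order $j$ at $x$ is $O(U^{k-1}\varpi_x\langle\alpha_x\rangle^{p-j})$. A mixed derivative at adjacent sites is bounded by the sum of the two corresponding bounds with $j=2$. Lemma 3.1 gives

$$\epsilon^{-2}\mathcal GU^k\le U^{k-1}\sum_x\varpi_x\Big(-c\epsilon^{-1}\langle\alpha_x\rangle^{p+2}+C_k\epsilon^{-3/2}\langle\alpha_x\rangle^p+C_k\epsilon^{-2}\langle\alpha_x\rangle^{p-2}\Big).$$

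By the inequalities of Young and Jensen, $y(t)=\int(\epsilon^{p/4}U)^kdQ_{\rho_t}$ satisfies

$$y'\le\epsilon^{-3/2}\big(C_k-c\,y^{1+2/(pk)}\big).$$

So $y(t)\le C_k$ for $t\ge\epsilon^{3/2}$, whatever $y(0)$ is. Since $|\alpha_{x_0}|^p\lesssim\epsilon^{-3/4}U$, we have $\epsilon|\alpha_{x_0}|^2\lesssim\epsilon^\vartheta(\epsilon^{p/4}U)^{2/p}$. This proves the bound.

The generator of the additive lattice equation has the same form, so the computation also applies to its invariant measure (2.3). ∎

### 3.2 Decay of the quantum variance

*Proof of Proposition 2.4.* We start from the regular state $S_{\epsilon/2}\rho$ and use the unscaled time $s\in[0,1/(2\epsilon)]$. The bounds of Lemma 3.2 hold on this whole interval.

**Step 1: a random pure state.** For a unit vector $\psi$ write $\langle A\rangle=\langle\psi,A\psi\rangle$, and set

$$\alpha_x=\langle a_x\rangle,\quad b_x=a_x-\alpha_x,\quad\Gamma_{xy}=\langle b_y^*b_x\rangle,\quad\Theta_{xy}=\langle b_xb_y\rangle,\quad\operatorname{Var}=\sum_x\Gamma_{xx}.$$

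Consider the Itô equation

$$d\psi=\Big(-\mathsf iH+\sum_J\big(\overline{\langle J\rangle}J-\tfrac12J^*J-\tfrac12|\langle J\rangle|^2\big)\Big)\psi\,ds+\sum_J(J-\langle J\rangle)\psi\,d\zeta_J.\tag{3.1}$$

Here the $W_J$ are independent standard complex Brownian motions, and $\zeta_J=W_J$ for the losses. For the pump $J=a_x^*$ we choose

$$d\zeta_J=g_1(\epsilon\nu\alpha_x^2)\,dW_J+g_2(\epsilon\nu\alpha_x^2)\,d\bar W_J.$$

Thus $|d\zeta_J|^2=ds$ for all $J$, while $(d\zeta_{a_x^*})^2=-\theta_x\,ds$ with $\theta_x=\theta(\epsilon\nu\alpha_x^2)$.

The product $\psi\psi^*$ is sesquilinear, so $(d\zeta_J)^2$ does not enter its Itô differential. Expanding shows that the drift of $\psi\psi^*$ is $\mathcal L(\psi\psi^*)$, and that the norm of $\psi$ is conserved. We draw $\psi(0)$ from the spectral decomposition of the starting state. Then $\mathbf E\,\psi\psi^*$ solves the Lindblad equation.

To avoid unbounded operators, we solve (3.1) for the finite-dimensional truncation $\mathcal L_M$ of Appendix A, with the starting state projected and normalized. It is then a smooth equation on a sphere. The truncation changes the drift computed below by at most $C_\epsilon M^2\|\mathbf 1_{\mathcal N=M}\psi\|$. By (A.1), the expectation of this error tends to zero as $M\to\infty$, and the moments of the truncated state converge. We fix $M$ so large that all these errors are $O(\epsilon^\infty)$, and omit them.

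**Step 2: the drift of the variance.** A direct computation gives

$$\mathcal L^*\sum_xn_x=L^3+\sum_x\big(a_x^*\,\mathcal L^*a_x+(\mathcal L^*a_x)^*a_x\big).$$

Since $\operatorname{Var}=\sum_x(\langle n_x\rangle-|\alpha_x|^2)$, its drift is

$$L^3+2\operatorname{Re}\sum_x\langle b_x^*\,\mathcal L^*a_x\rangle-\sum_x\frac{|d\alpha_x|^2}{ds}.\tag{3.2}$$

The linear terms of (2.1) contribute at most $C\epsilon\operatorname{Var}$ to the middle term. For the cubic term, at one site,

$$\langle b^*a^*a^2\rangle=\alpha^2\bar\Theta+2|\alpha|^2\Gamma+\bar\alpha\langle b^*b^2\rangle+2\alpha\langle b^{*2}b\rangle+\|b^2\psi\|^2 .$$

The third and fourth terms are at most $3|\alpha|\Gamma^{1/2}\|b^2\psi\|$ in total. Since $\operatorname{Re}\nu>0$, Young's inequality bounds the middle term of (3.2) by

$$C\epsilon\sum_x(1+|\alpha_x|^2)\Gamma_{xx}-2\operatorname{Re}\sum_x\epsilon\nu\alpha_x^2\,\bar\Theta_{xx}.\tag{3.3}$$

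The pump at $y$ contributes $(\delta_{xy}+\Gamma_{xy})\,d\zeta_{a_y^*}+\Theta_{xy}\,d\bar\zeta_{a_y^*}$ to $d\alpha_x$. Discarding the other, orthogonal, noises, we obtain

$$\begin{aligned}\sum_x\frac{|d\alpha_x|^2}{ds}&\ge\sum_{x,y}\Big(|\delta_{xy}+\Gamma_{xy}|^2+|\Theta_{xy}|^2-2\operatorname{Re}\big[\theta_y(\delta_{xy}+\Gamma_{xy})\bar\Theta_{xy}\big]\Big)\\&\ge L^3+2\operatorname{Var}-2\operatorname{Re}\sum_x\theta_x\bar\Theta_{xx}.\end{aligned}\tag{3.4}$$

The second inequality uses $|\theta_y|\le1$.

At a site with $\epsilon|\alpha_x|^2\le\epsilon^{\vartheta/2}$ we have $\theta_x=\epsilon\nu\alpha_x^2$. There the terms containing $\Theta_{xx}$ in (3.3) and (3.4) cancel exactly. This is the reason for our choice of noise. Therefore

$$\frac d{ds}\mathbf E\operatorname{Var}\le-\mathbf E\operatorname{Var}+C\sum_x\mathbf E\big[\langle(1+n_x)^2\rangle;\ \epsilon|\alpha_x|^2>\epsilon^{\vartheta/2}\big].$$

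**Step 3: conclusion.** We have $|\alpha_x|^{2k}\le\langle n_x^k\rangle$. By Lemma 3.2, the last sum is $O(\epsilon^\infty)$, and so is the probability that $\epsilon|\alpha_x|^2>\epsilon^{\vartheta/2}$ for some $x$. Initially $\mathbf E\operatorname{Var}\lesssim\epsilon^{-4}$. Hence $\mathbf E\operatorname{Var}=O(\epsilon^\infty)$ at the final time.

Since $\sum_xb_x^*b_x\ge1-\Lambda_\alpha$, we have $\|\psi\psi^*-\Lambda_\alpha\|_{\rm tr}\le2\operatorname{Var}^{1/2}$. Take for $\mathsf P$ the final law of $\alpha$, with the exceptional mass moved to the origin. ∎

## 4. The lattice equation by paracontrolled calculus

Sections 4 and 5 involve no quantum mechanics. Alongside (2.6) we consider the *additive lattice equation*, in which $g_1=1$, $g_2=0$, and $m_\epsilon$ is replaced by $m_\epsilon+c_3$. Let $Z(t)=\int_{-\infty}^tP_{t-s}\,dB(s)$. The random variable $X\ge1$ below is defined in Section 4.2, and its moments are bounded uniformly in $\epsilon$.

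**Theorem 4.1.** *Let $u^\epsilon$ solve either lattice equation, and let $T\ge1$.*

1. *If $\|u^\epsilon(0)\|_\infty\le\epsilon^{-1+\vartheta/4}$, then w.o.p. $\tau>T$ and, for $2\epsilon\le t\le T$,*
$$\|u^\epsilon(t)\|_\infty\lesssim\epsilon^{-1/2-\delta},\qquad\|u^\epsilon(t)-Z(t)\|_\infty\lesssim t^{-1/2}+X^7.$$
*In particular $\mathbf E\|u^\epsilon(t)\|_{-\sigma}^k\le C_{k,t}$ for every $t>0$.*
2. *Suppose that $u^\epsilon(0)$ is deterministic, that $\|u^\epsilon(0)\|_\infty\lesssim\epsilon^{-1/2-\delta}$ and $\|u^\epsilon(0)\|_{-3/5}\lesssim1$, and that its Fourier coefficients converge to those of $u_0\in\mathcal C^{-3/5}$. Then the solution $u$ of (1.1) from $u_0$ is global. Under the coupling of Section 4.2, $\iota u^\epsilon(t)\to u(t)$ in probability in $\mathcal C^{-3/5}$ for every $t>0$.*
3. *Equation (1.1) has a unique invariant probability measure $\Pi$. Uniformly in $u_0$ and $t\ge1$, the law of $u(t)$ is within $Ce^{-ct}$ of $\Pi$ in total variation, and $\mathbf E\|u(t)\|_{-\sigma}^k\le C_k$.*

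In the proof, constants may depend on $T$.

### 4.1 Besov-Hölder spaces and paraproducts

The case $\epsilon=0$ means $\mathbf T^3$. We write $fg=f\prec g+f\circ g+f\succ g$ for Bony's decomposition, with $f\prec g=\sum_{i\le j-2}D_if\,D_jg$. The following estimates hold uniformly in $\epsilon\ge0$ [GIP15, MP19]:

- $\|f\prec g\|_\beta\lesssim\|f\|_\infty\|g\|_\beta$;
- $\|f\prec g\|_{\alpha+\beta}\lesssim\|f\|_\alpha\|g\|_\beta$ if $\alpha<0$;
- $\|f\circ g\|_{\alpha+\beta}\lesssim\|f\|_\alpha\|g\|_\beta$ if $\alpha+\beta>0$;
- $\|(f\prec g)\circ h-f(g\circ h)\|_{\beta+\gamma}\lesssim\|f\|_\alpha\|g\|_\beta\|h\|_\gamma$ if $0<\alpha<1$ and $\beta+\gamma<0<\alpha+\beta+\gamma$.

Since $\mu>0$, summation by parts in Fourier space gives, for every $n$,

$$|D_jG(t,x)|\lesssim\frac{e^{-t/2-c4^jt}\,2^{3j}}{(1+2^j|x|)^n},\qquad|G(t,x)|\lesssim\frac{e^{-t/2}\,\ell^{-3}}{(1+|x|/\ell)^n},\quad\ell=(\epsilon+\sqrt t)\wedge1.\tag{4.1}$$

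We use norms adapted to the scale $\sqrt t$. For $0<t\le1$ and $\alpha>0$ put

$$\|f\|_{\alpha,t}=\|f\|_\infty+t^{\alpha/2}\|f\|_\alpha,\qquad\|f\|_{-\alpha,t}=\inf_{f=f_1+f_2}\big(\|f_1\|_\infty+t^{-\alpha/2}\|f_2\|_{-\alpha}\big),$$

$$[\phi]_t=\|\phi(t)\|_\infty+\sup_{t/2\le s\le t,\ x,y}\ t^{1/8}\frac{|\phi(t,x)-\phi(s,y)|}{(\sqrt{t-s}+|x-y|)^{1/4}} .$$

For $0<\alpha<\beta$, summing $2^{\alpha j}\min(1,(4^jt)^{-\beta/2})$ over $j$ gives

$$\|f\circ g\|_\infty+\|fg\|_{-\alpha,t}\lesssim t^{-\alpha/2}\|f\|_{-\alpha}\|g\|_{\beta,t}.\tag{4.2}$$

Write $If(t)=\int_0^tP_{t-s}f(s)\,ds$, and let $\bar I$ be the same integral started from $-\infty$. Suppose that $\|f(t)\|_{-\alpha,t}\le t^{-\gamma}$ with $\gamma<1$, and that $\frac14\le\beta<2-\alpha$. Then (4.1) gives the Schauder estimate

$$\|If(t)\|_{\beta,t}+[If]_t\lesssim t^{1-\gamma}.\tag{4.3}$$

### 4.2 Driving vectors and solutions

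Identify $\mathbf C$ with $\mathbf R^2$. Let $N$ be the symmetric real trilinear map with $N(u):=N(u,u,u)=\nu|u|^2u$. Define a matrix field $V$ and a field $W$ by

$$V\phi=-\nu\big(2(|Z|^2-c_1)\phi+Z^2\bar\phi\big),\qquad W=-\nu\bar I\big((|Z|^2-2c_1)Z\big).$$

The *driving vector* consists of the following fields. In $Z\circ W$ we take all products of real components.

| Field | $Z$ | $V$ | $W$ | $Z\circ W$ | $V\circ\bar IV-c_2$ | $V\circ W-c_2Z$ |
|---|---|---|---|---|---|---|
| Regularity | $-\frac12-\kappa$ | $-1-\kappa$ | $\frac12-\kappa$ | $-\kappa$ | $-\kappa$ | $-\frac12-\kappa$ |

At time $t$, add up these six norms and the norm of $W$ in $C^{1/8}([t-1,t];L^\infty)$. Let $X-1$ be the supremum over $t\in\mathbf R$ of $e^{-|t|/4}$ times this sum. We couple the noises by giving $dB/dt$ the Fourier coefficients of $\xi$ for $k\in(-L/2,L/2]^3$.

**Proposition 4.2.** *All moments of $X$ are bounded uniformly in $\epsilon$. Each Fourier coefficient of the driving vector converges in probability, locally uniformly in time. The same holds for smeared noise on $\mathbf T^3$, with the same limit.*

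The proof is in Section 5.1.

Let $\mathcal T$ be the set of multiples of $4^{-n}$ in $[0,T]$, where $n=\lceil\log_2L\rceil$. Take a starting time in $\mathcal T$, and shift it to $0$. For a solution of (2.6) define

$$Y(t)=\int_0^tP_{t-s}(\tilde g_1\,dB+\tilde g_2\,d\bar B),\qquad(\tilde g_1,\tilde g_2)=(g_1-1,g_2)(\epsilon^2\nu u^2)\,\mathbf 1_{|u|\le\epsilon^{-1/2-2\delta}}.$$

Following the paracontrolled ansatz of [MW17, HIN17], write

$$u=Z+Y+\phi,\qquad\phi=W+v,\qquad v_0=v(0).$$

As long as $\|u\|_\infty\le\epsilon^{-1/2-2\delta}$, expanding the cube gives

$$v=I(V\succ\phi)+w,\qquad w=P_tv_0+I(F+\mathcal E),\tag{4.4}$$

where

$$\begin{aligned}F={}&V\prec\phi+V\circ w+(V\circ W-c_2Z)+(V\circ\bar IV-c_2)\phi+\mathcal R\phi\\&-3N(Z,\phi,\phi)-N(\phi)+(\lambda+1)(Z+\phi),\\ \mathcal R\phi={}&V\circ I(V\succ\phi)-(V\circ\bar IV)\phi,\\ \mathcal E={}&VY-c_3(Z+\phi)-6N(Z,Y,\phi)+\mathcal E_0,\\ \mathcal E_0={}&(\lambda+1-c_2-c_3)Y-3N(Z,Y,Y)-N(\phi+Y)+N(\phi).\end{aligned}$$

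For the additive equation, and for smeared noise on $\mathbf T^3$, (4.4) holds with $Y=\mathcal E=0$.

Let $\eta\in\{0,\frac35\}$. We write $|v_0|_0=\|v_0\|_\infty$ and $|v_0|_{3/5}=\|v_0\|_{-3/5}$. For $t_*\le1$ set

$$\|(v,w)\|_{\eta,t_*}=\sup_{0<t\le t_*}t^{\eta/2}\big([v]_t+\|v(t)\|_{\sigma,t}+\|w(t)\|_{1+2\kappa,t}\big).$$

When this norm is at most $R$, we put

$$A=A(t)=t^{-\sigma/2}+Rt^{-\eta/2}.$$

Then $[\phi]_t\lesssim XA$. The next result, proved in Section 5.2, says that $c_3$ compensates the effect of the multiplicative noise.

**Proposition 4.3.** *The following holds w.o.p., simultaneously for all starting times in $\mathcal T$ and all $\eta$, $R$ and $t\le1$. If $\|(v,w)\|_{\eta,t}\le R$ and $\|u\|_\infty\le\epsilon^{-1/2-2\delta}$ on $[0,t]$, then*

$$\|\mathcal E(t)\|_{-\sigma,t}\lesssim\epsilon^\kappa X^2t^{-\sigma/2}A^2 .$$

### 4.3 Local estimates

**Lemma 4.4.** *If $\|(v,w)\|_{\eta,t}\le R$, then*

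$$\|V\succ\phi\|_{-1-\kappa,t}+\|F+N(v)\|_{-\sigma,t}\lesssim X^3t^{-\sigma/2}A^2 .$$

*Proof.* We begin with $\mathcal R\phi$. With sums over $|k-j|\le C$,

$$D_j(V\succ\phi)=\sum_kD_j(D_kV\,D_{\le k-2}\phi),\qquad D_jV=\sum_kD_jD_kV.$$

For $t/2\le s\le t$ we have

$$|D_{\le k-2}\phi(s,y)-\phi(t,x)|\lesssim XA(t)\min\Big(1,\frac{2^{-j}+\sqrt{t-s}+|x-y|}{\sqrt t}\Big)^{1/4}.$$

For $s\le t/2$ the kernel in (4.1) has the factor $e^{-c4^jt/2}$, and $\int_0^tA\lesssim tA(t)$. Integrating against this kernel gives

$$\|D_jI(V\succ\phi)-(D_j\bar IV)\phi\|_\infty\lesssim X^2A\,2^{-(1-\kappa)j}\min\big(1,(4^jt)^{-1/8}\big).$$

Multiply by $D_iV$ with $|i-j|\le1$, and sum. We obtain $\|\mathcal R\phi\|_\infty\lesssim X^3t^{-\kappa}A$.

The paraproduct estimates and (4.2) give

$$\|V\succ\phi\|_{-1-\kappa}\lesssim X^2A,\qquad\|V\prec\phi\|_{-\sigma}\lesssim X^2t^{-\sigma/2}A,\qquad\|V\circ w\|_\infty\lesssim Xt^{-(1+\kappa)/2}A.$$

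These suffice, because $t^{-\sigma/2}\le A$ and $1+\kappa\le2\sigma$.

The products $ZW$ and $ZWW$ have norm $O(X^3)$ in $\mathcal C^{-1/2-\kappa}$. For the second, decompose $WW$ by Bony's formula, and apply the commutator estimate to $(W\prec W)\circ Z$. Every remaining term is a field already estimated, or a product covered by (4.2), or a product of bounded functions. ∎

All the time singularities above are at worst $t^{-9/10}$. By (4.3), Lemma 4.4 and Proposition 4.3, the bound $\|(v,w)\|_{\eta,t}\le R$ implies

$$\|(v,w)\|_{\eta,t}\lesssim|v_0|_\eta+X^3\big(t^{1+\frac\eta2-\frac{3\sigma}2}+R^2t^{1-\frac\sigma2-\frac\eta2}\big)+t^{1-\eta}\sup_{s\le t}\big(s^{\eta/2}\|v(s)\|_\infty\big)^3.\tag{4.5}$$

**Lemma 4.5.** *Let $\eta=\frac35$ and $X,|v_0|_\eta\le M$. There is $t_*=t_*(M)>0$ such that, for every $\epsilon\ge0$, the system (4.4) with $\mathcal E=0$ has a unique solution with $\|(v,w)\|_{\eta,t_*}\le CM$. This solution is Lipschitz in $v_0$. The pair $(v,w)$ associated with (2.6) obeys the same bound on the event of Proposition 4.3, as long as $\|u\|_\infty\le\epsilon^{-1/2-2\delta}$.*

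*Proof.* All powers of $t$ in (4.5) are positive. The estimates behind it are multilinear, so they also apply to differences. Hence (4.4) with $\mathcal E=0$ is a contraction for small $t_*$. For (2.6), the norm is finite and continuous in $t$ on a fixed lattice, so (4.5) and a continuity argument give the bound. ∎

### 4.4 Coming down from infinity

We treat a large solution as a perturbation of the deterministic equation. This strategy for singular equations appears in [CG25].

**Lemma 4.6.** *There are $T_0\in\mathbf N$ and $C_0,c_0>0$ with the following property. Let $T_0^{1/2}\le R\le\epsilon^{-1}$. Suppose that $v=P_tv_0-IN(v)+e$ on $[0,t_*]$, where*

$$t_*\le T_0R^{-2},\qquad\|v_0\|_\infty\le2R,\qquad|e|\le c_0R.$$

*Then $|v|\le C_0R$. If $t_*=T_0R^{-2}$, then $\|v(t_*)\|_\infty\le R/4$.*

*Proof.* First let $e=0$. We claim that $\|v(t)\|_\infty\lesssim R\wedge t^{-1/2}$ for $t\le1$. For $t\le cR^{-2}$ this follows by contraction in $L^\infty$.

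For larger $t$ take $r=\sqrt t\vee\epsilon\asymp\sqrt t$, and $U(v)=\sum_x\varpi_x|v_x|^p$. Lemma 3.1 and Jensen's inequality give $U'\le Cr^{-2}U-cU^{1+2/p}$. Hence on $[t/2,t]$ the $L^p$ norm of $v$ on every ball of radius $r$ is at most $a=Cr^{3/p-1}$. By (4.1), for $s\le r^2$ the operator $P_s$ maps this uniformly local $L^p$ space to $L^\infty$ with norm $O(s^{-3/(2p)})$. Let $s_0=c't$, and set

$$y(s)=\sup_{s'\le s}\,(s')^{3/(2p)}\|v(t-s_0+s')\|_\infty .$$

Duhamel's formula gives $y\le Ca(1+y^2s^{1-3/p})$. Since $p>3$, the number $a^2s_0^{1-3/p}$ is small when $c'$ is small. So $y(s_0)\le2Ca$, which proves the claim.

Now choose $T_0$ so that this solution is at most $R/8$ at time $T_0R^{-2}$. By Gronwall's lemma, the perturbation $e$ changes it by at most $Ce^{CT_0}c_0R$. This is at most $R/8$ for small $c_0$. ∎

*Proof of Theorem 4.1(1).* The amplitude $R$ will run through powers of two.

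**Step 1: amplitudes above $\epsilon^{-1/2-\delta}$.** The noise coefficients are bounded, and $\int|G|^2\lesssim\epsilon^{-1}$. So the full stochastic convolution in (2.6) is at most $\epsilon^{-1/2-\delta/2}$ on $[0,T+1]$ w.o.p.

Suppose that $\|u(t_0)\|_\infty\le R$ with $\epsilon^{-1/2-\delta}\le R\le\epsilon^{-1}$. We have $|m_\epsilon|R^{-2}\lesssim\epsilon^{2\delta}$. Thus, during a time $T_0R^{-2}$, the noise and the term $(m_\epsilon+1)u$ contribute $o(R)$, as long as $|u|\le2C_0R$. By Lemma 4.6 and continuity, $|u|\le C_0R$ on this interval, and $|u|\le R/2$ at its end.

We halve $R$ until it reaches the order $\epsilon^{-1/2-\delta}$, which takes time $O(\epsilon^{1+2\delta})$. Afterwards we repeat the step with $R$ fixed. This gives $\tau>T$, and $|u|\lesssim\epsilon^{-1/2-\delta}$ from time $\epsilon/2$ on. The last bound holds from time $0$ if it holds initially.

**Step 2: smaller amplitudes.** Let $t_0\in\mathcal T$ with $t_0\ge\epsilon/2$. Suppose that $\|u(t_0)-Z(t_0)\|_\infty\le R$ and $C_1X^7\le R\le\epsilon^{-1}$, with $C_1$ large. Start (4.4) at $t_0$ with $\eta=0$, so that $\|v_0\|_\infty\le2R$.

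Let $t\le T_0R^{-2}$, and assume that $|v|\le2C_0R$ and $\|(v,w)\|_{0,t}\le C_2R$ up to time $t$. By (4.5),

$$\|(v,w)\|_{0,t}\le C(1+T_0C_0^3)R+CT_0C_2^2X^3R^\sigma .$$

The last term also bounds $e=I(V\succ\phi)+I(F+N(v)+\mathcal E)$. We have $X^3R^{\sigma-1}\le C_1^{\sigma-1}$, because $7(1-\sigma)>3$. Choose first $C_2$ and then $C_1$ large. The display and Lemma 4.6 then improve both assumptions strictly, so they persist up to time $T_0R^{-2}$.

We have $|W|\lesssim X$, and $|Y|\le1$ w.o.p. by (5.4). Therefore $\|u-Z\|_\infty\lesssim R$ on this interval, and $\|u-Z\|_\infty\le R/2$ at its end. The end time is again a multiple of $4^{-n}$.

We halve $R$ until it reaches the order $X^7$, and then keep it fixed. The level $R$ is reached by time $\epsilon+CR^{-2}$. This proves the second bound; if $C_1X^7>\epsilon^{-1/2-\delta}$, it already follows from Step 1. The moment bound follows from Proposition 4.2 and, on the exceptional event, from the polynomial bound stated after (2.6). ∎

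### 4.5 Convergence

*Proof of Theorem 4.1(2).* Pass to a subsequence along which the convergence in Proposition 4.2 is almost sure. By the Borel-Cantelli lemma, the events of overwhelming probability used above hold for all small $\epsilon$. Fix such a sample and a number $M$, and consider those $\epsilon$ for which $X\le M$.

By Step 1 above and Lemma 4.5, the pairs $(v^\epsilon,w^\epsilon)$ are bounded in $\|\cdot\|_{3/5,t_*}$ for some dyadic $t_*>0$. By (4.4), their Fourier coefficients are equicontinuous in time. Let $(v,w)$ be a limit point.

Test (4.4) against a fixed Fourier mode. Each term estimated in Lemma 4.4 is a series of products of dyadic blocks of $v$, $w$ and the driving vector. These series converge uniformly in $\epsilon$, since the inequalities between regularities are strict. A finite partial sum involves finitely many modes, on which lattice and continuum products agree for small $\epsilon$. Moreover $\mathcal E\to0$ by Proposition 4.3, and $Y\to0$ by (5.4).

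So $(v,w)$ solves (4.4) with $\epsilon=0$ and $\mathcal E=0$, and it is unique by Lemma 4.5. The same argument applies to smeared noise. Hence $Z+W+v$ is the solution of (1.1).

By part (1), $\|u^\epsilon-Z\|_\infty\lesssim t_*^{-1/2}+M^7$ on $[t_*,T]$. We can therefore repeat the argument with a fixed dyadic step until time $T$. At each $t>0$ the fields are bounded in $\mathcal C^{-\sigma}$, so they converge in $\mathcal C^{-3/5}$.

By Fatou's lemma, almost every sample has $X\le M$ infinitely often for some $M$. Thus $u$ is global, and $\mathbf 1_{X\le M}\|\iota u^\epsilon(t)-u(t)\|_{-3/5}\to0$ almost surely for every $M$. Tightness of $X$ gives convergence in probability. ∎

### 4.6 The invariant measure

*Proof of Theorem 4.1(3).* By Lemma 4.5 and part (2), equation (1.1) defines a Feller process. Any $u_0\in\mathcal C^{-3/5}$ has approximations as in part (2), obtained by truncating at frequency $\epsilon^{-1/2}$. So part (1) and the Markov property give the moment bound.

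We verify Doeblin's condition, in the spirit of [HM18b]. The moment bound provides $M$ with $\mathbf P(\|u(1)\|_{-\sigma}\le M)\ge\frac12$ for all $u_0$. We enlarge $M$ so that $\mathbf P(X\le M)\ge0.9$. In the next two steps we use the additive lattice equation, with bounds uniform in $\epsilon$.

**Step 1: small initial values.** Let $\|u_0\|_{-3/5},\|u_0'\|_{-3/5}\le r\le1$. Let $u^s$ be the solution from $su_0+(1-s)u_0'$. On $\{X\le M\}$, Lemma 4.5 gives $\|\partial_su^s(t)\|_\infty\lesssim r$ for $t\in[t_*/2,t_*]$.

Let $s(t)$ equal $1$ up to $t_*/2$ and then decrease linearly to $0$ at $t_*$. The process $u^{s(t)}(t)$ solves the equation from $u_0$ with an extra adapted drift, and it ends at $u^0(t_*)$. On $\{X\le M\}$ this drift is at most $Cr$. We stop the drift if it exceeds this bound. By Girsanov's theorem and Pinsker's inequality, the laws of $u^0(t_*)$ and $u^1(t_*)$ are within $0.1+Cr$ in total variation. Fix $r$ so that this is at most $\frac12$. The bound passes to the weak limit.

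**Step 2: reaching small values.** Let $\|u_0\|_{-\sigma}\le M$. On $[0,t_1]$ add the deterministic drift $-t_1^{-1}P_tD_{\le n}u_0$. Its image under $I$ is $-(t/t_1)P_tD_{\le n}u_0$, so Lemma 4.5 holds with constants independent of $t_1$. On $\{X\le M\}$, integrating the bounds in the proof of Lemma 4.4 gives, in $\mathcal C^{-3/5}$,

$$u(t_1)=P_{t_1}(u_0-D_{\le n}u_0)+(Z+W)(t_1)-P_{t_1}(Z+W)(0)+O(t_1^{1/10}).$$

Choose $n$ large and then $t_1$ small. The forced solution then satisfies $\|\iota u(t_1)\|_{-3/5}\le r$ with probability at least $\frac12$. By the Cameron-Martin theorem, the unforced solution does so with probability at least some $c>0$, uniformly in $u_0$ and $\epsilon$. This passes to the limit, because the ball is closed.

Consequently, the laws at time $1+t_1+t_*$ of any two solutions are within $1-c/4$ in total variation. Iteration gives the existence and uniqueness of $\Pi$, and the exponential rate. ∎

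## 5. Proof of the stochastic estimates

### 5.1 Convergence of driving vectors

*Proof of Proposition 4.2.* We adapt the computation of [HIN17, Section 5]. For $k\in(\mathbf Z/L\mathbf Z)^3$, let $|k|_*$ be one plus the distance from $k$ to $0$. For $\zeta=(\omega,k)$ put $|\zeta|_*=|\omega|^{1/2}+|k|_*$. The space-time Fourier transform of $G$ satisfies

$$|\hat G(\zeta)|\lesssim|\zeta|_*^{-2},\qquad|\hat G(\zeta+\zeta')-\hat G(\zeta')|\lesssim|\zeta|_*|\zeta'|_*^{-3}\quad\text{if }|\zeta'|_*\ge2|\zeta|_*.$$

Uniformly in $L$, we also have

$$|\cdot|_*^{-a}*|\cdot|_*^{-b}\lesssim|\cdot|_*^{5-a-b}\qquad(a,b<5<a+b).\tag{5.1}$$

We use the following criterion [HIN17, Section 5.1], which follows from hypercontractivity and Kolmogorov's theorem and holds equally on the lattice. Suppose that a stationary field in a fixed Wiener chaos has spectral density $O(|k|_*^{-2\beta}|\zeta|_*^{-2\gamma})$, with $\beta\ge0$ and $\gamma>1$. Then it has all moments in $C^s([0,1];\mathcal C^{\alpha-2s})$ for

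$$\alpha<\beta+\gamma-\tfrac52,\qquad0\le s<\tfrac{\gamma-1}2\wedge1.$$

By (5.1), a Wick monomial of degree $n\le3$ in $Z,\bar Z$ has spectral density $O(|\zeta|_*^{n-5})$. This settles $Z$, $V$ and $W$.

The other fields are resonant products of an integrated Wick monomial of degree $a$ and a Wick monomial of degree $b$, with $(a,b)=(3,1)$, $(2,2)$ or $(3,2)$. Expand them according to the number $r$ of contractions. The symbol $\psi_\circ$ of the resonant product satisfies $\psi_\circ(k_1,k_2)\lesssim(|k_1|_*/|k_1+k_2|_*)^\beta$ for every $\beta\ge0$.

**The terms with $r\le1$.** Take $\beta=\frac54$ if $(a,r)=(2,0)$, and $\beta=\frac34$ otherwise. Let $\zeta_1$ be the total frequency of the uncontracted variables in the first factor, and let $\zeta=(\omega,k)$ be the total frequency of the product. After integrating out the contracted variable by (5.1), the factor multiplying the uncontracted kernels is $O(|k|_*^{-\beta}|\zeta_1|_*^{\beta+r-2})$. The spectral density is therefore at most a constant times

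$$|k|_*^{-2\beta}\big(|\cdot|_*^{2\beta+a+r-9}*|\cdot|_*^{b-r-5}\big)(\zeta)\lesssim|k|_*^{-2\beta}|\zeta|_*^{2\beta+a+b-9}.$$

When $b=r$ there is no convolution, and the final bound is the same. The criterion gives every regularity below $2-\frac{a+b}2$, as required.

**The terms with $r=2$.** For $(2,2)$ they add up to $c_2$, because $\psi_\circ(k,-k)=1$. For $(3,2)$, subtracting $c_2Z$ leaves kernels of the form $\hat G(\zeta)(\Psi(\zeta)-\Psi(0))$. Up to complex conjugations,

$$\Psi(\zeta)=\int\psi_\circ(k+k',-k')\,\hat G(\zeta+\zeta')\,S(\zeta')\,d\zeta',\qquad|S(\zeta')|\lesssim|\zeta'|_*^{-3}.$$

The region $|\zeta'|_*\le C|\zeta|_*$ contributes $O(1+\log|\zeta|_*)$ to $\Psi(\zeta)-\Psi(0)$. Its complement contributes $O(1)$. This follows from the increment bound for $\hat G$ and the fact that $\psi_\circ(k+k',-k')=1$ unless $|k'|_*\lesssim|k|_*$. The criterion gives every regularity below $-\frac12$.

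Stationarity now yields the moment bounds for $X$.

These estimates tolerate the loss of a small power $c$ in any one frequency. So, for a fixed Fourier mode, the part of a kernel in which some spatial frequency exceeds $n$ is $O(n^{-c})$ in $L^2$, uniformly in $\epsilon$. The rest converges by dominated convergence. Its limit is the same for the lattice and for smeared noise. The uniform Hölder bounds in time make the convergence locally uniform. ∎

### 5.2 The quantum correction

*Proof of Proposition 4.3.* The set $\mathcal T$ has $O(\epsilon^{-2})$ elements, so it suffices to treat one starting time. We write $\epsilon^{a-}$ for a quantity bounded by $C\epsilon^{a-20\delta}$. The definitions give $|\tilde g_1|\le\epsilon^{2-}$ and $|\tilde g_2|\le\epsilon^{1-}$. Where the indicator equals one, they also give

$$\tilde g_2=-\tfrac12\epsilon^2\nu u^2+O(\epsilon^{3-}).\tag{5.2}$$

**Step 1: iterated integrals.** Let $n\le3$. Let $\mathcal J(z)$ be an $n$-fold iterated Itô integral of a product of $n$ translates of $G(z-\cdot)$ or $\overline{G(z-\cdot)}$. The integrators are $h_i\,dB+h_i'\,d\bar B$, with adapted coefficients bounded by constants $l_i$.

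We have $|\mathsf C(0,x)|\lesssim(\epsilon+|x|)^{-1}$. So the kernel of $D_j\mathcal J(z)$ has squared $L^2$ norm $O(2^{nj}|\log\epsilon|)$. Applying the Burkholder and Minkowski inequalities $n$ times gives, for every $q<\infty$,

$$\|D_j\mathcal J(z)\|_{L^q(\mathbf P)}\lesssim l_1\cdots l_n\,2^{nj/2}|\log\epsilon|^{1/2}.\tag{5.3}$$

Time increments are $O(\epsilon^{-C}|t-t'|^{1/2})$ in $L^q(\mathbf P)$. Hence the bound in (5.3) holds w.o.p. uniformly in $j$ and $z$, at the cost of a factor $\epsilon^{-\delta}$. In particular,

$$|Z|\le\epsilon^{-1/2-},\qquad|Y|\le\epsilon^{1/2-}.\tag{5.4}$$

For negative times $s$ we allow an extra factor $e^{|s|/8}$, which the decay of $G$ absorbs.

For fixed $z$, both $Z(z)$ and $Y(z)$ are terminal values of continuous martingales. Itô's formula writes a product of two such martingales as double integrals plus their bracket. It writes a product of three as triple integrals plus the three terms $M_i\langle M_j,M_k\rangle$.

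Put $K=\epsilon G^2$, and let $*_+$ denote space-time convolution over times after $0$. By (5.2),

$$\langle Z,Y\rangle=-\tfrac\nu2\,\epsilon K*_+u^2+O(\epsilon^{2-}),\qquad\langle\bar Z,Y\rangle=O(\epsilon^{1-}).\tag{5.5}$$

Write $\|z\|=|t|^{1/2}+|x|$. By (4.1),

$$\int|K(z)|\,(1+\|z\|/\epsilon)^{3/4}dz\lesssim1,\qquad|K|*_+A^k\lesssim A^k\quad(k=1,2).\tag{5.6}$$

In the second bound, the times before $t/2$ contribute only a fraction $O(1\wedge\epsilon/\sqrt t)$.

**Step 2: terms that vanish.** Since $c_2=O(|\log\epsilon|)$, the bounds of Step 1 give $|\mathcal E_0|\le\epsilon^{1/2-}X^2A^2$.

Next, $\epsilon u^2=\epsilon Z^2+O(\epsilon^{1/2-}XA)$. By (5.3), the field $\epsilon Z^2$ has norm $\epsilon^{1/8-}$ in $\mathcal C^{-1/8}$, and so do the double integrals in $ZY$ and $\bar ZY$. By (5.5), each of $ZY$ and $\bar ZY$ is thus the sum of a field of norm $\epsilon^{1/8-}$ in $\mathcal C^{-1/8}$ and a function bounded by $\epsilon^{1/2-}XA$. Then (4.2) gives

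$$\|N(Z,Y,\phi)\|_{-\sigma,t}\le\epsilon^{1/8-}X^2t^{-\sigma/2}A^2 .$$

**Step 3: the term $VY$.** The constant $c_1$ in $V$ removes the bracket $\langle Z,\bar Z\rangle$. By (5.3), the triple integrals have norm $\epsilon^{1-}2^{(3/2-\sigma)j_*}=\epsilon^{2\kappa-}$ in $\mathcal C^{-\sigma}$. By (5.5), the remaining terms are

$$\nu^2\epsilon\,\bar Z\,(K*_+u^2)+O(\epsilon^{1/2-}).$$

Insert $u^2=Z^2+2Z\phi+\big(2ZY+(\phi+Y)^2\big)$. The last bracket contributes $O(\epsilon^{1/2-}X^2A^2)$.

*The term $Z^2$.* By (5.6), replacing $*_+$ by the full convolution $*$ costs $\epsilon^{-1/2-}(\epsilon/\sqrt t)^{3/4}=\epsilon^{1/4-}t^{-3/8}$. Wick's formula splits $\nu^2\epsilon\bar Z(K*Z^2)$ into two parts.

The part in the third chaos has norm $\epsilon^{2\kappa-}$ in $\mathcal C^{-\sigma}$, by (5.3) and Minkowski's inequality. The other part is $\tilde K*Z$, where $\tilde K=2\nu^2\epsilon K\overline{\mathsf C}$. We have $|\tilde K|\lesssim|K|$, and $\int\tilde K=c_3$ by (2.2). Moreover

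$$\|D_jZ(z)-D_jZ(z-z')\|_{L^q(\mathbf P)}\lesssim2^{j/2}(2^j\|z'\|)^{1/2}.$$

With (5.6), this gives $\|\tilde K*Z-c_3Z\|_{-\sigma}\le\epsilon^{2\kappa-}$ w.o.p.

*The term $2Z\phi$.* By (5.6) and $[\phi]_t\lesssim XA$,

$$2\nu^2\epsilon\,\bar Z\,\big(K*_+(Z\phi)\big)=2\nu^2\epsilon\,\bar Z\,(K*Z)\,\phi+O(\epsilon^{1/4-}t^{-1/8}XA).$$

The coefficient of $\phi$ has mean $c_3$. Its centered part lies in the second chaos, and has norm $\epsilon^{1/8-}$ in $\mathcal C^{-1/8}$ by (5.3). We multiply it by $\phi$ using (4.2).

Adding these estimates, and using $A\ge t^{-\sigma/2}$, we obtain

$$\|VY-c_3(Z+\phi)\|_{-\sigma,t}\le\epsilon^{2\kappa-}X^2t^{-\sigma/2}A^2 .$$

The exceptional events do not depend on $R$ or $\eta$. Since $20\delta<\kappa$, the proposition follows. ∎

## Appendix A. The Lindblad semigroup

Let $\mathcal N=1+\sum_xn_x$ and $\|A\|_{(k)}=\|\mathcal N^kA\mathcal N^k\|_{\rm tr}$. An operator is *regular* if all these norms are finite. Coherent projections are regular.

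Let $\chi_M=\mathbf 1_{\mathcal N\le M}$. Replacing the jump operators $a_x^*$ by $\chi_Ma_x^*$ defines a Lindblad generator $\mathcal L_M$ on the finite-dimensional range of $\chi_M$. Particles are created at rate at most $\mathcal N+L^3$. Pairs are lost at rate

$$\epsilon\operatorname{Re}\nu\sum_xn_x(n_x-1)\ge\epsilon\operatorname{Re}\nu\,\big(\epsilon^3(\mathcal N-1)^2-\mathcal N\big).$$

Hence $\mathcal L_M^*\mathcal N^k\le\epsilon^{-C_k}$. The truncated semigroups therefore satisfy, uniformly in $M$,

$$\operatorname{Tr}(\mathcal N^k\rho_t)\le\operatorname{Tr}(\mathcal N^k\rho_0)+t\epsilon^{-C_k}.\tag{A.1}$$

For $M'>M$ and $A$ supported in the range of $\chi_M$, we have $\|(\mathcal L_{M'}-\mathcal L_M)A\|_{\rm tr}\le C_\epsilon M^{-1}\|A\|_{(2)}$. By Duhamel's formula and (A.1), the truncated evolutions converge as $M\to\infty$. The limit extends by density to a strongly continuous, completely positive, trace-preserving semigroup $S_t$, which again satisfies (A.1).

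For $t$ in a bounded interval we have

$$\|S_tA\|_{(k)}\lesssim\epsilon^{-C_k}\|A\|_{(k)},\qquad\|A\|_{(k)}^2\le\|A\|_{\rm tr}\|A\|_{(2k)}.\tag{A.2}$$

For $A$ of rank one, the first bound follows from (A.1) and the Cauchy-Schwarz inequality in a Kraus representation of $S_t$. The general case follows from the singular value decomposition of $\mathcal N^kA\mathcal N^k$. The second bound is the three-lines theorem. Thus $S_t$ preserves regular operators, and on them it is differentiable with generator $\epsilon^{-2}\mathcal L$.
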